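\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cla}[Thm]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Ma}{\mathbf{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\title{Existence and non-existence of minimal balls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study Plateau's problem for maps defined on the ball of dimension $k\geq 3$. White identified the infimum of volume in 1983, and we address the question whether it is attained. For smoothly embedded spheres in $\R^{k+1}$ we show that it is attained by a Lipschitz map, in every dimension. In general the answer is negative: there is a smoothly immersed sphere in $\R^{k+2}$ which bounds no Lipschitz or $W^{1,k}$ ball of least volume. Gluing a collar turns this example into an isometrically embedded sphere in a compact, Lipschitz connected metric space.
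\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
Douglas and Rad\'o solved Plateau's problem by minimizing area among maps defined on the disc, see \cite{Dou31}, \cite{Rad30}. Their theorem has proved very robust. By \cite{LW17} the target may be any proper metric space. By \cite{Cre19b} every closed Lipschitz curve in $\R^n$, however it intersects itself, bounds a disc of least area which lies in $W^{1,p}$ for some $p>2$. The latter result rests on an idea from Creutz's work \cite{Cre19a} on the space of minimal discs. Gluing a collar along a singular curve replaces it by a chord-arc curve and changes the filling area by a known amount. Hence estimates and compactness for minimal discs do not depend on how well the boundary is embedded.

In higher dimensions Plateau's problem is usually solved by currents instead of maps. The problem for maps was taken up by White in \cite{Whi83}. Let $k\geq3$, let $B\subset\R^k$ be the open unit ball and $S:=\partial B$. For a Lipschitz map $\gamma:S\to\R^n$ let $\Lambda(\gamma)$ be the set of $u\in W^{1,k}(B,\R^n)$ with trace $\gamma$, and put
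\[
\Vol(u):=\int_B|\partial_1u\wedge\dots\wedge\partial_ku|\,dx,\qquad \Fill(\gamma):=\inf_{u\in\Lambda(\gamma)}\Vol(u).
\]
We say that $u\in\Lambda(\gamma)$ is a \textit{minimal ball} bounded by $\gamma$ if $\Vol(u)=\Fill(\gamma)$. White proved that the infimum of volume among Lipschitz extensions is the least mass of an integral current with the same boundary. He also showed that the infimum is attained if a minimizing current is sufficiently regular. This covers smoothly embedded spheres in $\R^{k+1}$ for $k\leq6$. To our knowledge it has remained open whether the infimum is always attained, even for embedded spheres in $\R^{k+1}$. The difficulty is that minimizing currents are not known to be triangulable.

\begin{Thm}\label{t1}
Let $k\geq3$.
\begin{enumerate}
\item\label{t1a} Every smooth embedding $\gamma:S\to\R^{k+1}$ bounds a minimal ball which is Lipschitz.
\item\label{t1b} For every $n\geq k+2$ there is a smooth immersion $\gamma:S\to\R^n$ which bounds no minimal ball. If $n\geq2k-1$, then $\gamma$ may be chosen such that only one point has more than one preimage.
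\end{enumerate}
\end{Thm}

So the general existence question has a negative answer, already for a $2$-sphere in $\R^5$. The example persists if one allows reparametrizations of the boundary, see section~\ref{s4}. We do not decide the remaining cases of smooth embeddings into $\R^n$ with $n\geq k+2$ and of singular boundaries in $\R^{k+1}$.

\subsection{Byproducts}
In \cite{Cre19a} and \cite{Cre19b} the collar transfers results from chord-arc curves to singular ones. We use it in the opposite direction, to transfer non-existence from a singular sphere to an undistorted one. This shows that the theorem of Lytchak and Wenger has no analogue for balls. For recent work on filling Lipschitz spheres in metric spaces see \cite{VW26}.

A metric space $X$ is \textit{Lipschitz connected} if there is a constant $C$ such that every $L$-Lipschitz map from a Euclidean unit sphere to $X$ has a $CL$-Lipschitz extension to the ball. A map $v\in W^{1,k}(B,X)$ \textit{spans} a topological sphere $\Gamma\subset X$ if its trace is a continuous map $S\to\Gamma$ of degree $\pm1$.

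\begin{Thm}\label{t2}
For every $k\geq3$ there are a compact, geodesic, Lipschitz connected metric space $X$ and an isometric copy $\Gamma\subset X$ of the round sphere $S$ such that no map has least volume among the maps in $W^{1,k}(B,X)$ spanning $\Gamma$.
\end{Thm}

The construction behind theorem~\ref{t1}.\ref{t1b} also shows that non-existence is typical, and that it occurs for injective boundary maps.

\begin{Thm}\label{t3}
Let $k\geq3$.
\begin{enumerate}
\item Let $n\geq k+2$. In the space of $1$-Lipschitz maps $S\to\R^n$ with the uniform distance, the maps which bound a minimal ball form a meagre set.
\item Let $n\geq2k-1$. There is a smooth injective map $S\to\R^n$ which is an immersion away from one point and bounds no minimal ball.
\end{enumerate}
\end{Thm}

\subsection{Ideas of proof}
A minimal ball parametrizes a minimizing current without cancellation, and its inverse has bounded variation. Suppose that the current contains two almost coinciding sheets, joined along a fine lattice of branch loci. Then the inverse must take almost the same values on both sheets. If the energies stayed bounded as the lattice gets finer, a limit map would cover a disc twice while using only one preimage for each point. So the energies blow up, although the boundaries can be kept smoothly bounded. This is carried out in section~\ref{s3}. The variation bound is a version of the estimate for slices in \cite{AK00}. Minimizers whose topology accumulates at a boundary point appear in a different context in \cite{DDH19}.

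For hypersurfaces the singular set is quantitatively small. In section~\ref{s5} this allows us to repeat White's construction on all scales without increasing the Lipschitz constant. The self-similar use of perforated cubes there goes back to \cite{Kau79}, see also \cite{WY14}.

\section{Plateau's problem and minimal balls}
\subsection{Reminder: Currents and Sobolev maps}
For currents we refer to \cite{Fed69} and \cite{Sim83}. A \textit{cycle} is a compactly supported integral $(k-1)$-current $P$ in $\R^n$ with $\partial P=0$. Let $\Fill(P)$ be the least mass of an integer rectifiable current with boundary~$P$. A current $T$ which attains it is a \textit{minimizer} for $P$. Minimizers exist and are supported in the convex hull of $\spt P$. If $y\in\spt T$ and $B(y,r)\cap\spt P=\emptyset$, then
\begin{equation}\label{e1}
\Ma(T\res B(y,r))\geq\omega_kr^k.
\end{equation}
For a Lipschitz map $\gamma:S\to\R^n$ we denote the cycle $\gamma_\#[S]$ by $[\gamma]$. The sphere $S$ carries the angular distance.

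Let $u\in\Lambda(\gamma)$. There is a Borel set $A_u\subset B$ of full measure which is a countable union of sets on which $u$ is Lipschitz. Define a measure $\nu_u$ on $\R^k\times\R^n$ by
\begin{equation}\label{e2}
\int h\,d\nu_u:=\int_Bh(x,u(x))\,|\partial_1u\wedge\dots\wedge\partial_ku|\,dx=\int_{\R^n}\sum_{x\in A_u\cap u^{-1}(y)}h(x,y)\,d\Hm^k(y).
\end{equation}
The second equality is the area formula. The current $T_u(\alpha):=\int_Bu^*\alpha$ is integer rectifiable. Its multiplicity at $y$ counts the points of $A_u\cap u^{-1}(y)$ with signs. Approximating $u$ by Lipschitz maps with the same trace gives
\begin{equation}\label{e3}
\int_B\varphi\,u^*d\omega=\int_S\varphi\,\gamma^*\omega-\int_Bd\varphi\wedge u^*\omega
\end{equation}
for smooth functions $\varphi$ and smooth compactly supported $(k-1)$-forms $\omega$. In particular $\partial T_u=[\gamma]$, and $\Fill([\gamma])\leq\Ma(T_u)\leq\Vol(u)$.

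\begin{Thm}[\cite{Whi83}]\label{t4}
Let $k\geq3$ and let $\gamma:S\to\R^n$ be Lipschitz. Then the infimum of $\Vol(u)$ over all Lipschitz extensions $u$ of $\gamma$ equals $\Fill([\gamma])$.
\end{Thm}

Hence $\Fill(\gamma)=\Fill([\gamma])$. If $u$ is a minimal ball, then $T_u$ is a minimizer and $\Ma(T_u)=\Vol(u)$. So there is no cancellation: for $\Hm^k$-almost every $y$ all points of $A_u\cap u^{-1}(y)$ count positively, and their number is the multiplicity of $T_u$ at $y$.

\subsection{Limits of minimal balls}
We write $\gamma_j\to\gamma$ if the maps $\gamma_j$ converge uniformly to $\gamma$ and have bounded Lipschitz constants. Put
\[
e(\gamma):=\inf\left\{\int_B|Du|^k\,dx\ \Big|\ u\text{ is a minimal ball bounded by }\gamma\right\}.
\]
Thus $e(\gamma)=\infty$ iff $\gamma$ bounds no minimal ball.

\begin{Lem}\label{l1}
Let $\gamma_j\to\gamma$, and let $u_j\in\Lambda(\gamma_j)$ be minimal balls for which $\int|Du_j|^k$ is bounded. Then there is a minimal ball $u\in\Lambda(\gamma)$ such that along a subsequence $u_j\to u$ weakly in $W^{1,k}$ and $\nu_{u_j}\to\nu_u$ weakly. In particular $\gamma_j\to\gamma$ implies $e(\gamma)\leq\liminf e(\gamma_j)$.
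\end{Lem}
\begin{proof}
The linear homotopy from $\gamma_j$ to $\gamma$ is a collar whose volume tends to zero. So $\Fill(\gamma_j)\to\Fill(\gamma)$. A subsequence of $(u_j)$ converges weakly to some $u\in\Lambda(\gamma)$. For bounded continuous $h\geq0$ the integrand in \eqref{e2} is nonnegative, polyconvex and of growth $k$. By \cite{AF84}
\[
\int h\,d\nu_u\leq\liminf\int h\,d\nu_{u_j}.
\]
Taking $h=1$ shows that $u$ is a minimal ball and that $\Vol(u_j)\to\Vol(u)$. Now apply the inequality to $h$ and to $\sup h-h$.
\end{proof}

We call $q\in\R^n$ \textit{free} for a cycle $P$ if some ball around $q$ is disjoint from the supports of all minimizers for $P$. For example all points outside the convex hull of $\spt P$ are free.

\begin{Lem}\label{l2}
Assume that $\bar B(q,3r)$ is disjoint from the supports of all minimizers for $P$. Then there is $\eta>0$ with the following property. Let $R$ be a compactly supported integral $k$-current with $\Ma(R)\leq\eta$ such that $\spt\partial R$ misses $\{r<|y-q|<3r\}$. Then the support of every minimizer for $P+\partial R$ misses $\partial B(q,2r)$.
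\end{Lem}
\begin{proof}
Otherwise there are such currents $R_i$ with $\Ma(R_i)\to0$ and minimizers $T_i$ for $P+\partial R_i$ whose supports meet $\partial B(q,2r)$. By \eqref{e1} the mass of $T_i$ in $B(q,3r)$ is at least $\omega_kr^k$. The currents $T_i-R_i$ have boundary $P$ and their masses tend to $\Fill(P)$. So a subsequence converges to a minimizer $T$ for $P$. As $T$ is supported in the open set $\R^n\setminus\bar B(q,3r)$, lower semicontinuity gives $\Ma(T)\leq\Fill(P)-\omega_kr^k$. This is a contradiction.
\end{proof}

\section{Spheres without minimal balls}\label{s3}
\subsection{Branched double covers}
Let $n\geq k+2$. Write $\R^n=\R^k\times\C\times\R^{n-k-2}$ and identify $\R^k$ with the first factor. We denote its points by $a=(z,t)\in\C\times\R^{k-2}$ and the coordinate on the second factor by $w$.

Fix an integer $m\geq1$ and a nonempty bounded open set $\Omega\subset\R^k$ of finite perimeter. Let $p_j$ be a polynomial which has a simple zero at each point of $j^{-1}(\Z+i\Z)$ of modulus at most $j$, and no other zeros. For numbers $\epsilon_j>0$ put
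\[
V_j:=\{(z,t,w,0)\ |\ w^2=\epsilon_j^2\,p_j(z)^{2m+1}\},\qquad V_j^*:=V_j\cap\{w\neq0\}.
\]
We orient $V_j$ by the projection onto $\R^k$. Let $R_j$ be the current of integration over the part of $V_j$ above $\Omega$. Set $(\sigma_1,\dots,\sigma_6):=(1,1,1,1,-1,-1)$.

\begin{Lem}\label{l3}
The current $R_j$ is the only minimizer for $\partial R_j$. There are $C^m$ functions $f_{j,1},\dots,f_{j,6}:\R^k\to\C$, depending only on $z$, such that
\begin{equation}\label{e4}
R_j=\sum_{i=1}^6\sigma_i\,(\mathrm{id},f_{j,i})_\#[\Omega].
\end{equation}
If $\epsilon_j\to0$ fast enough, then $f_{j,i}\to0$ locally in $C^m$.
\end{Lem}
\begin{proof}
Choose smooth functions $\chi_1,\chi_2$ on the unit circle. Let $\chi_1$ equal $1$ on the right half and vanish near $-1$. Let $\chi_2$ equal $1$ on the left half and vanish near $1$. Put $\chi_3:=\chi_1\chi_2$ and $\psi_l(\zeta):=\chi_l(\zeta/|\zeta|)\,\zeta^{m+1/2}$, using a branch of the root on a suitably slit plane. Then $\psi_l\in C^m(\C,\C)$. At each point $\chi_1$ or $\chi_2$ equals $1$, so as $0$-chains
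\[
[\zeta^{m+1/2}]+[-\zeta^{m+1/2}]=[\psi_1]+[-\psi_1]+[\psi_2]+[-\psi_2]-[\psi_3]-[-\psi_3].
\]
The functions $\pm\epsilon_j\psi_l\circ p_j$ therefore satisfy \eqref{e4} and the last assertion. In particular $R_j$ is an integral current.

Let $\kappa$ be the K\"ahler form in the variables $(z,w)$ and $dt:=dt_1\wedge\dots\wedge dt_{k-2}$. Then $\kappa\wedge dt$ is a calibration on $\R^k\times\C$. It calibrates exactly the planes $L\times\R^{k-2}$ with $L$ a complex line, see \cite{HL82}. So $R_j$ is a minimizer. Any other minimizer $R$ for $\partial R_j$ is compactly supported in $\R^k\times\C$ and is calibrated too. Put $F:=w^2-\epsilon_j^2p_j^{2m+1}$ and
\[
\theta:=\sum_{G\in\{F,\,zF,\,wF\}}i\,dG\wedge d\bar G\wedge dt.
\]
This form is exact and vanishes on $V_j$, so $R(\theta)=R_j(\theta)=0$. It is nonnegative on calibrated planes, and positive on them where $F\neq0$. Hence $R$ is supported in $V_j$. By the constancy theorem $R-R_j$ has constant multiplicity on the connected unbounded manifold $V_j^*$. So $R=R_j$.
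\end{proof}

From now on $\epsilon_j$ is chosen as in lemma~\ref{l3}. Then $\Ma(R_j)\to2\Hm^k(\Omega)$.

\begin{Thm}\label{t5}
Let $0$ be free for the cycle $P$. Then there is $r_0>0$ such that the following holds whenever $\Omega\subset B(0,r_0)$.
\begin{enumerate}
\item For large $j$ every minimizer for $P+\partial R_j$ is the sum of $R_j$ and a minimizer for $P$.
\item If $\gamma_j\to\gamma$ and $[\gamma_j]=P+\partial R_j$, then $e(\gamma_j)\to\infty$.
\end{enumerate}
\end{Thm}
\begin{proof}
Take $r$ and $\eta$ as in lemma~\ref{l2} with $q=0$. Choose $r_0<r/2$ such that $3\omega_kr_0^k\leq\eta$. For large $j$ the sphere $\partial B(0,2r)$ splits each minimizer for $P+\partial R_j$ into minimizers for $P$ and for $\partial R_j$. So lemma~\ref{l3} gives the first assertion.

Assume that the second one fails. After passing to a subsequence we have minimal balls $u_j\in\Lambda(\gamma_j)$ and $u\in\Lambda(\gamma)$ as in lemma~\ref{l1}. Fix open cubes $K\Subset K'\Subset\Omega$ and let $W$ be the ball of radius $r/2$ around $0$ in $\R^{n-k}$. For large $j$ we have $T_{u_j}=R_j$ in $U:=K'\times W$. As there is no cancellation, almost every $y\in V_j\cap U$ has exactly one preimage $x_j(y)\in A_{u_j}$, and $\Hm^k$-almost every other point of $U$ has none. For almost every $a\in K'$ let $x_j^+(a)$ and $x_j^-(a)$ be the values of $x_j$ at the two points above $a$, in any order.

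\textbf{The inverse has bounded variation.} Apply \eqref{e3} to the coordinate functions $\varphi$ of $\R^k$. For every smooth $(k-1)$-form $\omega$ with compact support in $U$ we get
\begin{equation}\label{e5}
\left|\int_{V_j}x_j\,d\omega\right|\leq C\|\omega\|_\infty\left(\Lip(\gamma_j)^{k-1}+\int_B|Du_j|^{k-1}\right)\leq C\|\omega\|_\infty.
\end{equation}
Here and below $C$ does not depend on $j$. Compactly supported forms on the submanifold $V_j^*\cap U$ extend to $U$ with comparable supremum norm. So the total variation of $x_j$ on $V_j^*\cap U$ is at most $C$. Next let $\omega$ be the pullback of a test form on $K'$, multiplied by a cutoff function on $W$ which equals $1$ near $0$. Then \eqref{e5} shows that $x_j^++x_j^-$ is bounded in $BV(K')$. So we may assume that $(x_j^++x_j^-)/2$ converges in $L^1(K)$ to a Borel map $\bar x$.

\textbf{The two preimages are close.} The slopes of $V_j$ above $K'$ tend to zero. So we may measure the variation of $x_j$ in the flat metric pulled back from $K'$. The open discs of radius $1/j$ around the points of $j^{-1}(\Z+i\Z)$ cover $\C$ with overlap at most four. Write $K=K_1\times K_2\subset\C\times\R^{k-2}$ and let $\Delta$ be one of these discs which meets $K_1$. For large $j$ we have $\Delta\times K_2\subset K'$, and the centre of $\Delta$ is the only zero of $p_j$ in $\Delta$. Going once around it exchanges the two sheets. So the part $V_\Delta$ of $V_j^*$ above $\Delta\times K_2$ has polar coordinates
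\[
(s,\vartheta,t)\in(0,1/j)\times(\R/4\pi\Z)\times K_2,
\]
and the sheets are exchanged by $\vartheta\mapsto\vartheta+2\pi$. This rotation moves each point along an arc of length at most $2\pi/j$. The translation estimate for $BV$ functions gives
\[
\int_{\Delta\times K_2}|x_j^+-x_j^-|\,da\leq\frac{2\pi}{j}\,|Dx_j|(V_\Delta).
\]
Summing over $\Delta$ yields $\int_K|x_j^+-x_j^-|\,da\leq C/j$.

\textbf{The limit violates the area formula.} Let $h$ be continuous with compact support in $\R^k\times K\times W$. By lemma~\ref{l1} and the previous steps
\[
\int h\,d\nu_u=\lim_{j\to\infty}\int_{V_j}h(x_j(y),y)\,d\Hm^k(y)=2\int_Kh(\bar x(a),a)\,da.
\]
So the set $G:=\{(\bar x(a),a)\ |\ a\in K\}$ satisfies $\nu_u(G)=2\Hm^k(K)$. But for each $y$ there is at most one $x$ with $(x,y)\in G$. Hence \eqref{e2} gives $\nu_u(G)\leq\Hm^k(K)$, a contradiction.
\end{proof}

\subsection{Immersed spheres}
\begin{proof}[Proof of theorem~\ref{t1}.\ref{t1b}]
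Write $a=(a',\tau)\in\R^{k-1}\times\R$. As $k\geq3$, the functions $f_{j,i}$ depend only on $a'$. Choose a smooth closed convex hypersurface in $\R^k$ which contains the unit disc $D$ of $\R^{k-1}\times\{0\}$ and reaches into $\{\tau<-2\}$. Take twelve copies of it, six with each orientation. Form their oriented connected sum along immersed tubes in the half-space $\{\tau<-1\}$ of $\R^n$. The result is a smooth immersion $\gamma_0:S\to\R^n$ with twelve sheets over $D$. The set $N:=\gamma_0^{-1}(0)$ consists of their centres. The cycle $[\gamma_0]$ is supported in $\{\tau\leq-1\}$, so $0$ is free for it.

Fix an open $C^1$-neighbourhood $\mathcal U$ of $\gamma_0$ such that every map in its closure which vanishes on $N$ is an immersion and has no further zeros. Call $\gamma\in\mathcal U$ \textit{admissible} if it agrees with $\gamma_0$ near $N$ and $0$ is free for $[\gamma]$.

\begin{Cla}\label{c1}
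Let $\gamma$ be admissible and let $W$ be an open neighbourhood of $N$. Every $\gamma'$ which agrees with $\gamma$ on $W$ and is sufficiently $C^1$-close to $\gamma$ is admissible.
\end{Cla}
Indeed choose $r$ such that $\bar B(0,3r)$ misses $\gamma(S\setminus W)$ and the supports of all minimizers for $[\gamma]$. The linear homotopy gives a current $R$ of small mass with $\partial R=[\gamma']-[\gamma]$, supported outside this ball. By lemma~\ref{l2} the minimizers for $[\gamma']$ miss $\partial B(0,2r)$. Their parts inside this sphere have no boundary and hence vanish. This proves the claim.

Let $\mathcal X$ be the closure in $C^\infty(S,\R^n)$ of the set of smooth admissible maps. It is a nonempty Baire space of immersions. For each $L$ the set $\{e>L\}$ is open in $\mathcal X$ by lemma~\ref{l1}. We show that it is dense.

Let $\gamma$ be smooth and admissible and let $m\geq1$. Take $r_0$ from theorem~\ref{t5} for $P=[\gamma]$. Choose a closed disc $D'\subset D\cap B(0,r_0/2)$ with $0\notin D'$ over which all twelve sheets of $\gamma$ agree with those of $\gamma_0$. Let $b\geq0$ be a nonzero smooth function of small $C^m$-norm supported in the interior of $D'$. Let $\chi$ be a cutoff function supported in $D'$ which equals $1$ on $\spt b$. Put $\Omega:=\{0<\tau<b(a')\}$. By \eqref{e4} we have, up to a global sign,
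\[
\partial R_j=\sum_{i=1}^6\sigma_i\Big((\mathrm{id},b,\chi f_{j,i})_\#[D]-(\mathrm{id},0,\chi f_{j,i})_\#[D]\Big).
\]
Six of these twelve graphs have positive sign and six have negative sign. Over $D'$ replace the twelve flat sheets of $\gamma$ by the graphs of the corresponding sign. This gives a convergent sequence of $C^m$ maps $\gamma_j$ with $[\gamma_j]=[\gamma]+\partial R_j$. For large $j$ they are $C^m$-close to $\gamma$. By theorem~\ref{t5} they satisfy $e(\gamma_j)>L$, and they are admissible since $0\notin\spt R_j$. Fix such a $j$ and smooth $\gamma_j$ away from $N$. By lemma~\ref{l1} and claim~\ref{c1} both properties persist. So $\{e>L\}$ is dense, and a generic $\gamma\in\mathcal X$ has $e(\gamma)=\infty$.

Finally let $n\geq2k-1$ and let $A\subset S\setminus N$ be compact. The maps which are injective on $A$ form an open subset of $\mathcal X$, as $\mathcal X$ consists of immersions. This subset is dense by general position and claim~\ref{c1}. So $0$ is the only multiple point of a generic $\gamma\in\mathcal X$.
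\end{proof}

\subsection{Generic and injective spheres}
\begin{Lem}\label{l4}
Let $\gamma:S\to\R^n$ be Lipschitz and equal to a constant $q$ on a nonempty open set $D\subset S$. Assume that $q$ is free for $[\gamma]$. Then for all $L$ and $m\geq1$ there are smooth maps $\xi:S\to\R^n$ of arbitrarily small $C^m$-norm, supported in $D$, such that $e(\gamma+\xi)>L$.
\end{Lem}
\begin{proof}
We may assume $q=0$. Choose cutoff functions $\lambda_1,\dots,\lambda_6$ with disjoint supports in $D$ such that $\lambda_i=1$ on a disc $D_i$. Choose smooth maps $c_i:S\to S$ of degree $\sigma_i$ which are constant outside $D_i$. For small $s>0$ let $\Omega:=B(0,s)\subset\R^k$ and
\[
\xi_j:=\sum_{i=1}^6\lambda_i\cdot\big(sc_i,f_{j,i}(sc_i),0\big).
\]
Outside the discs $D_i$ this map has rank at most $1<k-1$. So $[\gamma+\xi_j]=[\gamma]+\partial R_j$ by \eqref{e4}. For large $j$ the $C^m$-norm of $\xi_j$ is at most $Cs$, and $e(\gamma+\xi_j)>L$ by theorem~\ref{t5}. By lemma~\ref{l1} we may replace $\xi_j$ by a smooth approximation.
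\end{proof}

\begin{proof}[Proof of theorem~\ref{t3}]
Denote by $\gamma^1$ the first coordinate of $\gamma$ and by $e_1$ the first basis vector.

\textbf{(1)} By lemma~\ref{l1} it suffices to show that $\{e>L\}$ is dense. Let $\Lip(\gamma)<1$ and let $\gamma^1$ be maximal at $p$. For small $\delta$ let $c:S\to S$ be a $(1+O(\delta))$-Lipschitz map of degree one which collapses $B(p,3\delta)$ to $p$ and moves points by at most $3\delta$. Put
\[
\gamma':=\gamma\circ c+\min\left\{\delta,\tfrac12(3\delta-d(p,\cdot))_+\right\}e_1.
\]
Then $\gamma'$ is close to $\gamma$, $\Lip(\gamma')<1$ and $[\gamma']=[\gamma]$. On $B(p,\delta)$ it equals $\gamma(p)+\delta e_1$, which lies outside the convex hull of $\gamma(S)$. So lemma~\ref{l4} applies.

\textbf{(2)} Fix $p\in S$. Consider the closed subset of $C^\infty(S,\R^n)$ formed by the maps which satisfy $\gamma^1\leq0$ and vanish to infinite order at $p$. The maps which vanish near $p$ are dense in it. Given such a $\gamma$, choose a smooth function $\lambda:S\to[0,1]$ which vanishes near $p$, equals $1$ on $\spt\gamma$ and equals $1/2$ on some disc $D$. The cycle of $\gamma-\delta\lambda e_1$ is a translate of $[\gamma]$, supported where the first coordinate is at most $-\delta$. So the value $-\delta e_1/2$ taken on $D$ is free for it. By lemma~\ref{l4} the open set $\{e>L\}$ is dense.

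Given a compact set $A\subset S\setminus\{p\}$, we can also arrange that $\lambda=1$ near $A$. This leaves room for a general position perturbation near $A$. So the maps which are injective and immersive on $A$ form an open dense set as well. Baire's theorem completes the proof.
\end{proof}

\section{Mapping cylinders}\label{s4}
We first dispose of reparametrizations of the boundary.

\begin{Lem}\label{l5}
Let $\varphi\in W^{1-1/k,k}(S,S)$ be continuous and of degree one. Then there is a map in $W^{1,k}(S\times(0,1),S)$ with traces $\varphi$ and $\mathrm{id}_S$.
\end{Lem}
\begin{proof}
The harmonic extension $\bar\varphi:B\to\R^k$ lies in $W^{1,k}$ and is continuous up to the boundary. So $\bar\varphi/|\bar\varphi|$ is defined on a thin shell along $S$. On the inner sphere of this shell it is smooth and of degree one, hence smoothly homotopic to the identity.
\end{proof}

Let $\gamma$ be the immersion from theorem~\ref{t1}.\ref{t1b}. Suppose that $u\in W^{1,k}(B,\R^n)$ has trace $\gamma\circ\varphi$, where $\varphi$ is continuous and of degree one. Locally $\gamma$ has a Lipschitz left inverse, so lemma~\ref{l5} applies to $\varphi$. Gluing to $u$ the image of this homotopy under $\gamma$ gives an element of $\Lambda(\gamma)$ of the same volume. So the problem with free boundary parametrization has no solution either.

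\begin{proof}[Proof of theorem~\ref{t2}]
Rescale $\gamma$ to be $1$-Lipschitz and let $Y\subset\R^n$ be a closed ball containing $\gamma(S)$. Let $X$ be the metric space obtained by gluing the product $S\times[0,\pi]$ to $Y$ along $(x,0)\sim\gamma(x)$. The description of the glued metric in \cite[lemma~3.1]{Cre19a} uses only that $\gamma$ is $1$-Lipschitz, and so it holds in every dimension. It shows that $X$ is compact and geodesic and that $Y$ embeds isometrically. Two points of the cylinder are joined by a shortest path either within the cylinder or through $Y$. Hence $X\setminus Y$ is locally isometric to $S\times(0,\pi]$, and $\Gamma:=S\times\{\pi\}$ is isometric to $S$. For $s\in[0,1]$ the map $H_s:X\to X$ which fixes $Y$ and sends $(x,t)$ to $(x,st)$ is $1$-Lipschitz.

\textbf{$X$ is Lipschitz connected.} Let $f$ be an $L$-Lipschitz map from a Euclidean unit sphere to $X$. If its image is within distance $100L$ of $Y$, then $H_s\circ f$ is a $CL$-Lipschitz homotopy into $Y$, where we can cone off. Otherwise $L<\pi/100$ and the image lies in a ball of radius $2L$ of the cylinder. Such balls are uniformly bi-Lipschitz to convex sets, so we can cone off again.

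\textbf{The infimum is not attained.} For $v\in W^{1,k}(B,X)$ the volume is the integral of the Busemann Jacobian. By \cite{Kar07} it equals $\int_X\mathrm{card}(A_v\cap v^{-1}(y))\,d\Hm^k(y)$, with $A_v$ as before. Put $c:=\Hm^k(X\setminus Y)$. We may project Lipschitz extensions of $\gamma$ to $Y$ and attach the cylinder to them. So by theorem~\ref{t4} the infimum in question is at most $\Fill(\gamma)+c$.

Now let $v$ span $\Gamma$. The map $\psi:X\to\R^k$ given by $\psi(x,t)=tx/\pi$ and $\psi|_Y=0$ is Lipschitz. After a reflection of $B$, lemma~\ref{l5} applies to the trace of $\psi\circ v$. So without changing the volume we may assume that $v$ has trace $x\mapsto(x,\pi)$. Then $T_{\psi\circ v}=[B]$, and hence almost every point of $X\setminus Y$ has a preimage in $A_v$. Furthermore $H_0\circ v\in\Lambda(\gamma)$, and the points of $Y\setminus\gamma(S)$ have the same preimages under $v$ and under $H_0\circ v$. As $\Hm^k(\gamma(S))=0$ and $\gamma$ bounds no minimal ball,
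\[
\Vol(v)\geq\Vol(H_0\circ v)+c>\Fill(\gamma)+c.\qedhere
\]
\end{proof}

\section{Hypersurfaces}\label{s5}
\subsection{Straightening}
Let $\gamma:S\to\R^{k+1}$ be a smooth embedding and let $T$ be a minimizer for $[\gamma]$. As $S$ is connected, by \cite{HS79} the current $T$ has multiplicity one and $\spt T=M\cup\Sigma$. Here $M$ is a smooth hypersurface with boundary $\gamma(S)$, and the singular set $\Sigma$ is a compact $\Hm^k$-null set disjoint from $M$. Near $\Sigma$ we have $T=\partial[E]$ for a set $E$ which locally minimizes perimeter. This follows from the decomposition into boundaries of nested sets \cite{Sim83} and the strict maximum principle \cite{Sim87}.

Let $\rho(y)$ be the supremum of those $r\in[0,1]$ for which $B(y,r)$ misses $\Sigma$ and the second fundamental form of $M$ is bounded by $1/r$ in $B(y,r)$. The function $\rho$ is $1$-Lipschitz and vanishes exactly on $\Sigma$. We need the following weak form of the known estimates for the regularity scale.

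\begin{Thm}[\cite{CN13}, \cite{NV20}]\label{t6}
There are $C_0,R_0>0$ such that for $0<r<R\leq R_0$ the part of $\{\rho<r\}$ in any ball of radius $R$ can be covered by $C_0(R/r)^{k-2}$ balls of radius $r$.
\end{Thm}

We write $\ell(Q)$ for the side length of a cube $Q$ and $Q^+$ for its $\ell(Q)/2$-neighbourhood. A family of objects has \textit{finitely many types} if it is finite up to translations and scalings. The next lemma is Whitney's triangulation argument \cite{Whi57} on a variable scale.

\begin{Lem}\label{l6}
There is a bi-Lipschitz homeomorphism $\Phi$ of $\R^{k+1}$ fixing $\Sigma$ such that $T':=(\Phi^{-1})_\#T$ and $E':=\Phi^{-1}(E)$ are locally polyhedral away from $\Sigma$, and the following holds. For each constant $K$ the pairs $(Q,E'\cap Q^+)$ have finitely many types, where $Q$ runs through the dyadic cubes near $\Sigma$ on which $\ell(Q)\leq\rho\leq K\ell(Q)$.
\end{Lem}
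\begin{proof}
Extend $M$ slightly beyond its boundary. There is $c>0$ such that for all $y\in M$ only one sheet of $M$ meets $B(y,4c\rho(y))$. Near $\Sigma$ this holds because two nearby, almost flat sheets contradict the minimality of $E$. Elsewhere it holds by compactness. So for small $c$ the signed distance $d$ to $M$ is smooth on the tube of width $c\rho$, and $|D^2d|\leq C/\rho$ there.

Let $\delta$ be a small power of $2$. Decompose $\R^{k+1}\setminus\Sigma$ into the maximal dyadic cubes $W$ with $\ell(W)\leq\delta\min_W\rho$. The side lengths of adjacent cubes differ by a factor of at most $2$. Coning successively over the subdivided faces gives a triangulation whose simplices have finitely many types, independent of $\delta$. At each vertex in the tube round $d$ to a multiple of $\delta\ell(W)$, where $W$ is a smallest cube containing the vertex. Let $\tilde d$ be the piecewise affine interpolation of these values. Then
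\[
|\tilde d-d|\leq C\delta^2\rho,\qquad|\nabla\tilde d-\nabla d|\leq C\delta.
\]
Choose a cutoff function $\chi$ supported in the tube of width $c\rho/2$, equal to $1$ in the tube of width $c\rho/4$, with $|\nabla\chi|\leq C/\rho$. Let $\Phi$ move points along the normals of $M$, changing $d$ into $d+\chi(\tilde d-d)$. Near $\gamma(S)$ use tubular coordinates $(x,g,d)\in\gamma(S)\times\R^2$ in which the original $M$ is $\{d=0,\ g\geq0\}$. There treat $g$ in the same way at the same time, and cut off where $g$ is far from $0$. Outside the tube let $\Phi$ be the identity.

Then $\Lip(\Phi-\mathrm{id})\leq C\delta$, so $\Phi$ is a bi-Lipschitz homeomorphism for small $\delta$. The preimage of $M$ is $\{\tilde d=0\}$, respectively $\{\tilde d=0,\ \tilde g\geq0\}$ near the boundary. For $Q$ as in the statement, $Q^+$ meets boundedly many cubes $W$, all of size comparable to $\ell(Q)$. On the simplices which meet $\{\tilde d=0\}\cap Q^+$, the vertex values of $\tilde d/\ell(Q)$ lie in a fixed finite set. This proves the last assertion.
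\end{proof}

\subsection{Collars of volume zero}
Let $I:=[0,1]$. A \textit{perforated cube} is obtained from $I^k$ by removing the interiors of finitely many disjoint closed subcubes of $(0,1)^k$. The following observation is the basis of \cite{Whi83}.

\begin{Lem}\label{l7}
Let $Z$ be a finite $(k-2)$-connected simplicial complex and let $A$ be a perforated cube. Every Lipschitz map $f:\partial A\to Z$ with $f_*[\partial A]=0$ in $H_{k-1}(Z)$ has a Lipschitz extension to $A$.
\end{Lem}
\begin{proof}
As $k\geq3$, the complex $Z$ is simply connected and $\pi_{k-1}(Z)=H_{k-1}(Z)$. So there is a continuous extension. It can be made Lipschitz because $Z$ is a Lipschitz neighbourhood retract.
\end{proof}

We will only use complexes $Z$ of dimension $k-1$. Their Lipschitz images are $\Hm^k$-null, so these extensions carry no volume.

For example let $R$ be a polyhedral $k$-chain of multiplicity one, and let $\alpha:\partial I^k\to\R^{k+1}$ be piecewise linear with $[\alpha]=\partial R$. Triangulate a large cube so that $R$ is simplicial and the image of $\alpha$ lies in the $(k-1)$-skeleton $Z$. Map one subcube of $I^k$ onto each simplex of $R$ and apply lemma~\ref{l7} to the rest. We get a Lipschitz extension of $\alpha$ which \textit{covers $R$ once}. This means that $\Hm^k$-almost every point has one preimage if it lies on $R$, and none otherwise.

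We also need the following operation. Let $\beta_i:I^{k-1}\to\R^{k+1}$ be finitely many Lipschitz maps with $\beta_i\equiv y_i$ on $\partial I^{k-1}$, and let $y\in\R^{k+1}$. Choose subcubes of $I^{k-1}$, or of $\partial I^k$, whose concentric doubles are disjoint. The \textit{bouquet} of the $\beta_i$ at $y$ is a rescaled copy of $\beta_i$ on the $i$-th subcube. On the rest of the double it runs along the segment from $y_i$ to $y$, and elsewhere it equals $y$. Its cycle is the sum of the cycles of the $\beta_i$.

\begin{proof}[Proof of theorem~\ref{t1}.\ref{t1a}]
Let $N$ be a large and $\ell_0$ a small power of $2$. A \textit{cube of depth $j\geq0$} is a closed dyadic cube in $\R^{k+1}$ of side $\ell_0N^{-j}$. A \textit{face} is a $k$-dimensional face of such a cube. The \textit{children} of a cube or face are those of the next depth contained in it. Orient parallel faces alike and write $\partial[Q]=\sum_Fs(Q,F)[F]$.

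Call a cube $Q$ \textit{bad} if $\min_Q\rho<\ell(Q)$, and \textit{good} otherwise. Children of good cubes are good. For small $\ell_0$ all bad cubes lie near $\Sigma$, where $T'=\partial[E']$. Call a face \textit{active} if it is a face of a bad cube. By theorem~\ref{t6} a bad cube has at most $C_1N^{k-2}$ bad children, with $C_1$ independent of $N$. So a face has at most $2C_1N^{k-2}$ active children. Fix $N\geq2\sqrt{k+1}$ so large that this many disjoint closed cubes of side $2/N$ fit into $(0,1)^{k-1}$. As $\rho$ is $1$-Lipschitz,
\begin{equation}\label{e6}
\text{a face of a good cube has no active children.}
\end{equation}

From now on we consider only bad cubes, their children, and the faces of these cubes. Lemma~\ref{l6} applies to the good cubes among them. For a face $F$ of a good cube let $w_F$ be the part of $[F]$ which is covered by $E'$ from the side of smaller coordinates. It is a polyhedral chain and the sum of the chains $w_{F'}$ of the children of $F$. For a good cube $Q=\prod[a_i,b_i]$ let $T_Q$ be the restriction of $T'$ to $\prod[a_i,b_i)$. Then $T_Q=\partial[E'\cap Q]-\sum_Fs(Q,F)w_F$, and so
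\begin{equation}\label{e7}
\partial T_Q=-\sum_Fs(Q,F)\,\partial w_F.
\end{equation}
Fix $J\geq2$. All constants below are independent of $J$.

\textbf{Step 1: faces.} For each face $F$ of depth at most $J$ we define a map $\beta_F:I^{k-1}\to\R^{k+1}$ which sends $\partial I^{k-1}$ to the centre of $F$ and satisfies $\Lip(\beta_F)\leq L\ell(F)$.

If $F$ is not active, let $\beta_F$ be a piecewise linear map with cycle $\partial w_F$, for example a bouquet of boundaries of simplices. The pairs $(F,w_F)$ have finitely many types and we make one choice for each type. So $\Lip(\beta_F)\leq L_0\ell(F)$. If $F$ is active and of depth $J$, let $\beta_F$ be constant.

If $F$ is active and of smaller depth, let $\beta_F$ be the bouquet of the maps of its children. Active children are placed in subcubes of side $1/N$, and the others in subcubes of a fixed small size. We fix one arrangement for each pattern of active children. On the subcube of an active child the Lipschitz constant is inductively at most $N\cdot L\ell(F)/N=L\ell(F)$. Everywhere else it is at most $C(N,L_0)\ell(F)$. So a sufficiently large $L$ works.

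For a cube $Q$ let $\alpha_Q:\partial I^k\to\R^{k+1}$ be the bouquet at the centre of $Q$ of the maps $\beta_F$ of its faces, in a fixed arrangement. Here $\beta_F$ is precomposed with a reflection if $s(Q,F)=1$.

\textbf{Step 2: cubes.} For each cube $Q$ of depth at most $J$ we define an extension $u_Q:I^k\to\R^{k+1}$ of $\alpha_Q$ with $\Lip(u_Q)\leq L'\ell(Q)$.

If $Q$ has depth $J$, let $u_Q$ be the cone over $\alpha_Q$. Let $Q$ be good and of smaller depth. By \eqref{e6} and \eqref{e7} the map $\alpha_Q$ is piecewise linear and $[\alpha_Q]=\partial T_Q$. The pairs $(\alpha_Q,T_Q)$ have finitely many types. For each type choose an extension which covers $T_Q$ once. In both cases $\Lip(u_Q)\leq L_1\ell(Q)$.

Now let $Q$ be bad and of depth less than $J$. Place the maps $u_{Q'}$ of its children in disjoint subcubes of $(0,1)^k$. Again the subcubes have side $1/N$ for bad children and a fixed small size for good ones. It remains to define $u_Q$ on a perforated cube $A$.

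Take the $(k-1)$-skeleton of an abstract simplex with one vertex for $Q$, one for each child of $Q$, and one for each face of these cubes. At the vertex of each face $F'$ of a child attach a sphere $S_{F'}=I^{k-1}/\partial I^{k-1}$. The resulting complex $Z$ is $(k-2)$-connected. Let $h:Z\to\R^{k+1}$ send the vertices to the corresponding centres, be affine on the skeleton, and equal $\beta_{F'}$ on $S_{F'}$. Then $\Lip(h)\leq C\ell(Q)$ by step~1. All faces of $Q$ are active, so the prescribed values on $\partial A$ have the form $h\circ f$ for a Lipschitz map $f:\partial A\to Z$. Moreover
\[
f_*[\partial A]=-\sum_Fs(Q,F)\sum_{F'\subset F}[S_{F'}]+\sum_{Q'}\sum_{F'}s(Q',F')[S_{F'}]=0,
\]
because the faces in the interior of $Q$ cancel. Extend $f$ by lemma~\ref{l7} and set $u_Q:=h\circ f$ on $A$.

The pair $(A,f)$ depends only on the patterns of bad and active children. So finitely many extensions suffice, and $u_Q$ is $C\ell(Q)$-Lipschitz on $A$. A bound of the same form holds on the subcubes of good children. On the subcubes of bad children the Lipschitz constant is inductively at most $L'\ell(Q)$. So a sufficiently large $L'$ works.

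\textbf{Step 3: conclusion.} Let $T_0$ be the restriction of $T'$ to the complement of the half-open bad cubes of depth $0$. It is a polyhedral chain. Call a face of one of these cubes \textit{inner} if it belongs to two of them, and \textit{outer} otherwise. By \eqref{e6} the map $\beta_F$ of an outer face is piecewise linear, has cycle $\partial w_F$ and does not depend on $J$. As in \eqref{e7}
\[
\partial T'=\partial T_0-\sum_{Q\text{ bad of depth }0}\ \sum_{F\text{ outer}}s(Q,F)\,\partial w_F.
\]
Identify $\bar B$ with $I^k$ by a bi-Lipschitz map. Prescribe $\Phi^{-1}\circ\gamma$ on $\partial I^k$, and place the simplices of $T_0$ and the maps $u_Q$ of the bad cubes of depth $0$ in disjoint subcubes. Triangulate a large cube so that $T_0$ is simplicial. We also require its $(k-1)$-skeleton to contain $\spt\partial T'$, the segments in the bouquets $\alpha_Q$ and the images of the maps of the outer faces. Attach to this skeleton one sphere for each inner face. As in step~2 the prescribed boundary values factor through the resulting complex, in a way which does not depend on $J$. They are null-homologous there by the last formula, since the inner faces cancel. So lemma~\ref{l7} gives extensions $u_J$ of $\Phi^{-1}\circ\gamma$ with bounded Lipschitz constants.

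There are at most $CN^{(k-1)J}$ cubes of depth $J$, and each of their cones has volume at most $CN^{-kJ}$. Apart from these cones, $u_J$ covers almost every point of $\spt T'$ at most once and $\Hm^k$-almost no other point. By the area formula
\[
\Vol(\Phi\circ u_J)\leq\Ma(T)+CN^{-J}.
\]
A subsequence of $(\Phi\circ u_J)$ converges uniformly to a Lipschitz extension $u$ of $\gamma$. By lower semicontinuity $\Vol(u)\leq\Ma(T)=\Fill(\gamma)$.
\end{proof}

\end{document}
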